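\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Prob}[Thm]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\mathbf n}
\newcommand{\q}{\mathbf q}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathcal P}

\begin{document}

\title{On blow-up rates for the harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite-time singularities of the $1$-equivariant harmonic map heat flow from the plane to the sphere. Each consists of a single bubble, whose phase converges and whose scale is asymptotic to $c\,(T-t)^L|\log(T-t)|^{-2L/(2L-1)}$ for some integer $L\geq1$. Thus the rates predicted by van den Berg, Hulshof and King, and realized by Rapha\"el and Schweyer, are the only ones. The same holds on the disc, for all equivariant Dirichlet data but one.
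\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Introduction}

In 1992, K.-C. Chang, W.-Y. Ding and R. Ye \cite{CDY} showed that the harmonic map heat flow
\begin{equation}\label{HMF}\tag{$HMF$}
u_t=\Delta u+|\nabla u|^2u,
\end{equation}
for maps from a disc to $S^2\subset\C\times\R$, can become singular at a finite time $T$. Their solutions are \emph{corotational}: in polar coordinates $u=(e^{i\varphi}\sin\theta,-\cos\theta)$, where $\theta(r,t)$ solves
\begin{equation}\label{corot}
\theta_t=\theta_{rr}+\frac1r\theta_r-\frac{\sin 2\theta}{2r^2}.
\end{equation}
Near the singularity, $\theta$ is close to a harmonic ``bubble'' $2\arctan(r/\lambda(t))$ with $\lambda(t)\to0$. By matched asymptotic expansions, van den Berg, Hulshof and King \cite{BHK} found a discrete family of laws for the scale:
\begin{equation}\label{RL}\tag{$R_L$}
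\lambda(t)\sim c\,\frac{(T-t)^L}{|\log (T-t)|^{\frac{2L}{2L-1}}},\qquad L=1,2,\ldots
\end{equation}
Rapha\"el and Schweyer \cite{RS1,RS2} proved that each of these laws occurs on the plane, for well-prepared initial data. The converse, that \emph{every} singularity obeys one of them, has to our knowledge remained open. For arbitrary solutions we are aware only of upper bounds on $\lambda$, such as $\lambda=o(T-t)$ \cite{AHM}.

One obstacle is the zero mode of the linearized operator, which is generated by dilations of the bubble. Zero modes also obstruct gradient estimates for heat kernels, and Devyver \cite{Dev} deals with them there. He differentiates the solution, so as to obtain a form which solves a heat equation of Schr\"odinger type and does not see the zero modes. He also adds an operator of finite rank to gain positivity, after which the potential can be treated as a perturbation, uniformly in the spectral parameter. Our nonlinear, time-dependent argument resembles these two steps. It applies to all equivariant maps, whether or not they are corotational, and it gives the following result.

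\begin{Thm}\label{main_intro}
Let $u:\R^2\times(0,T)\to S^2$ be a smooth equivariant solution of \eqref{HMF} with bounded energy, whose gradient is unbounded as $t\to T<\infty$. Then there are an integer $L\geq1$ and $c>0$ such that
$$\|\nabla u(t)\|_{\infty}\sim c\,\frac{|\log (T-t)|^{\frac{2L}{2L-1}}}{(T-t)^L}\qquad\text{as }t\to T.$$
\end{Thm}

\subsection{Preliminaries}

We write $f\lesssim g$ if $f\leq Cg$, with a constant that may depend on the solution, and $f\simeq g$ if $f\lesssim g\lesssim f$. We write $f\sim g$ if $f/g\to1$. The disc of radius $\rho$ centered at the origin is denoted by $B_\rho$, and $\n=(0,1)\in\C\times\R$ is the north pole.

Let $D$ be the plane or a disc centered at the origin. A map $u:D\to S^2$ is \emph{equivariant} if
$$u(re^{i\varphi})=\big(e^{i\varphi}\xi(r),v_3(r)\big).$$
We call $v=(\xi,v_3)$ its profile, and we put $h=|\xi|$, so that $|\nabla u|^2=|v_r|^2+h^2/r^2$. Corotational maps are those with $\xi$ real. For $\ell\in\C\setminus\{0\}$, the bubble $U_\ell$ is the harmonic map with profile
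$$Q_\ell(r)=\left(\frac{2r\ell}{r^2+|\ell|^2},\frac{r^2-|\ell|^2}{r^2+|\ell|^2}\right).$$
Its scale is $|\ell|$, and its phase is $\arg\ell$.

By a \emph{singular solution} we mean a smooth equivariant solution of \eqref{HMF} on $D\times(0,T)$, $T<\infty$, such that $\sup_t\int_D|\nabla u|^2<\infty$ and $\nabla u$ is unbounded in every neighborhood of $(0,T)$. No boundary condition is imposed. The point $u(0,t)$ is a pole, independent of $t$. After a reflection of the target and a parabolic rescaling, we assume
$$u(0,t)=-\n,\qquad B_2\subset D,\qquad T>2.$$
The local energy inequality gives $\int_1^T\int_{B_1}|u_t|^2<\infty$. We shall use the standard $\varepsilon$-regularity lemma of Schoen and Struwe (see \cite{St1,St2}) in the following form.

\begin{Lem}\label{epsreg}
There are $\varepsilon_0,C>0$ with the following property. Let $f\geq0$ be smooth on $B\times[t_0-R^2,t_0]$, where $B$ is a disc of radius $R$. Assume that $(\partial_t-\Delta)f\leq 2f^2$, and that $\int_Bf(t)\leq\varepsilon_0$ for all $t$. Then $f\leq CR^{-2}$ on $\frac12B\times[t_0-R^2/4,t_0]$.
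\end{Lem}

The lemma applies to $f=|\nabla u|^2$. By equivariance, the disc of center $x$ and radius $\varepsilon|x|$ carries only a fraction $O(\varepsilon)$ of the energy. With parabolic regularity, this gives
\begin{equation}\label{scaleinv}
|\partial_t^i\nabla^ju(x,t)|\leq C_{ij}|x|^{-2i-j},\qquad 0<|x|\leq1,\ 1\leq t<T.
\end{equation}
In the same way, $u$ extends smoothly to $t=T$ on $D\setminus\{0\}$. The map $u^*=u(\cdot,T)$ is called the \emph{body map}. It has finite energy, and it is real analytic on $D\setminus\{0\}$, because smooth solutions of analytic parabolic systems are analytic in the space variables \cite{Fr}.

We now introduce the derivative of $u$ on which the article is based. Let $X(v)=\n-v_3v$ be the gradient of the height function on $S^2$, so that $|X|=h$, and set
$$\q=v_r-\frac1rX(v)\in T_vS^2.$$
This represents the $1$-form $\bar\partial u$, and it vanishes for every bubble $U_\ell$. For $t<T$ it is smooth in $r\geq0$ and vanishes at $r=0$. Since $|\q|^2=|\nabla u|^2-\frac2r\partial_rv_3$, the function $|\q|^2$ is smooth on $D$, and
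\begin{equation}\label{bogo}
\int_{B_\rho}|\nabla u|^2=\int_{B_\rho}|\q|^2+4\pi\big(1+v_3(\rho)\big).
\end{equation}
Let $D_r,D_t$ be the covariant derivatives along $v$. Equation \eqref{HMF} reads $v_t=D_rv_r+v_r/r+v_3X/r^2$. Since $\nabla X=-v_3\,\mathrm{Id}$, we obtain
\begin{equation}\label{factor}
v_t=D_r\q+\frac{1-v_3}{r}\q,\qquad D_t\q=D_rv_t+\frac{v_3}{r}v_t.
\end{equation}
Together with $\partial_rv_3=h^2/r+\q\cdot X$, these yield the Bochner formula
\begin{equation}\label{B}\tag{$B$}
D_t\q=D_r^2\q+\frac1rD_r\q-W\q,\qquad W=\frac{2(1-v_3)}{r^2}+\frac{\q\cdot X}{r}.
\end{equation}
Since $h^2\leq2(1-v_3)$, we have
\begin{equation}\label{Wlow}
W\geq\frac{1-v_3}{r^2}-\frac12|\q|^2.
\end{equation}
Hence Lemma \ref{epsreg} also applies to $f=|\q|^2$.

Finally, we quote a backward uniqueness theorem.

\begin{Thm}[\cite{ESS}]\label{BU}
Let $f$ be a smooth, bounded, vector-valued function on $\{|x|>\rho\}\times[0,t_0]$. If $|f_t+\Delta f|\leq C(|f|+|\nabla f|)$ and $f(\cdot,0)=0$, then $f\equiv0$.
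\end{Thm}

\subsection{Our results}

A classification has to answer two questions.

\begin{Ques}\label{Q1}
Can several bubbles concentrate at the origin at the same time?
\end{Ques}

\begin{Ques}\label{Q2}
Does the scale of the bubble always obey one of the laws \eqref{RL}? Does its phase converge?
\end{Ques}

For corotational maps the answer to Question \ref{Q1} is known to be negative \cite{vdH,Kim}. We first extend this to all equivariant maps.

\begin{Thm}\label{one}
Let $u$ be a singular solution. There are $r_1>0$, $t_1<T$ and a continuous function $\ell:[t_1,T)\to\C\setminus\{0\}$ such that $\lambda:=|\ell|\lesssim T-t$, and
$$|\nabla(u(t)-U_{\ell(t)})|\lesssim1+\log_+\frac{\lambda(t)}{r}\quad\text{on }B_{r_1}\setminus\{0\},\qquad \|\nabla u(t)\|_{L^\infty(B_{r_1})}\sim\frac{2\sqrt2}{\lambda(t)}.$$
In particular, exactly one bubble forms.
\end{Thm}

Our main result answers Question \ref{Q2}.

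\begin{Thm}\label{rates}
Let $u$ be a singular solution. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] There are an integer $L\geq1$ and $c\in\C\setminus\{0\}$ such that
$$\ell(t)=c\,\frac{(T-t)^L}{|\log (T-t)|^{\frac{2L}{2L-1}}}\Big(1+O\big(|\log(T-t)|^{-1/4}\big)\Big).$$
\item[(ii)] The body map is the constant $\n$, and $\lambda(t)\lesssim e^{-c/(T-t)}$ for some $c>0$.
\end{itemize}
\end{Thm}

The second alternative can be ruled out by global information.

\begin{Cor}\label{global}
Let $u$ be a singular solution. Assume either that $D=\R^2$, or that $D$ is a disc and $u$ is continuous up to $\partial D$, with time-independent boundary values different from the constant $\n$. Then \emph{(i)} holds.
\end{Cor}

\begin{Rem}
On the plane the list is exact. Every $L$ occurs by \cite{RS2}, and then every $c$ occurs by scaling and rotation. On the disc, Corollary \ref{global} covers the solutions of \eqref{corot} with $\theta(0,t)=0$ whose boundary value is not an odd multiple of $\pi$.
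\end{Rem}

\begin{Rem}
The proof identifies $L$. At the parabolic scale, $\q$ is asymptotically proportional to the Laguerre polynomial of degree $L-1$ in the variable $r^2/(4(T-t))$. For instance, a corotational solution in case (i) has $L=1$ whenever $r\theta_r-\sin\theta$ does not change sign near the singularity.
\end{Rem}

One case of the Dirichlet problem is not settled here.

\begin{Prob}
Can (ii) occur on a disc with the constant boundary value $\n$?
\end{Prob}

\subsection{Comparison with existing results in the literature}

The sharp results on rates that we know of are constructions. Besides \cite{RS1,RS2}, D\'avila, del Pino and Wei \cite{DPW} built solutions without symmetry that obey $(R_1)$. These theorems describe particular solutions, whereas Theorem \ref{rates} makes no assumption on the initial data.

For general corotational solutions, Jendrej and Lawrie \cite{JL} proved a decomposition into bubbles which is continuous in time. Towers of bubbles were excluded by van der Hout \cite{vdH} on the disc, and more recently by T.~Kim \cite{Kim}. Our proof of Theorem \ref{one} does not use these results. Angenent, Hulshof and Matano \cite{AHM} obtained the bound $\lambda=o(T-t)$. Waldron \cite{Wa} obtained polynomial upper bounds for almost holomorphic maps, without symmetry. Theorem \ref{rates} gives the optimal bound $\lambda\lesssim(T-t)/\log^2(T-t)$ for every singular solution.

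The dynamics of the higher-index analogues of \eqref{corot} have been classified by K.~Kim and Merle \cite{KM} for index at least $3$, and by Jeong and T.~Kim \cite{JK} for index $2$. In those cases all solutions are global, so index one is the case in which finite-time rates have to be classified. A quantization theorem of a similar kind was proved by Mizoguchi \cite{Mi} for the supercritical Fujita equation, by counting intersections. That tool is unavailable for maps that are not corotational. We also recall that for suitable targets the bubble can wind without converging \cite{To2}.

Several of our tools are classical. Formula \eqref{B} and the moving frame of Section \ref{sec3} come from the generalized Hasimoto transform \cite{CSU,GNT}. The $\varepsilon$-regularity of the $\bar\partial$-energy is used in \cite{LY,Wa}. The mechanism behind Theorem \ref{one} is a dynamic form of Topping's repulsion between holomorphic and antiholomorphic bubbles \cite{To1}. The selection of a dominant mode goes back to \cite{FK,MZ}, and Gaussian weights were used for parabolic unique continuation in \cite{Po}. The logarithmic shift of eigenvalues caused by a small hole also governs the Stefan problem \cite{HR}.

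\subsection{Strategy for the proof of Theorem \ref{rates}}

Passing from $u$ to $\q$ removes the zero mode, as exterior differentiation does in \cite{Dev}. In self-similar variables, \eqref{B} becomes
$$q_\tau+\A q+\V q\approx0,$$
where $\A$ is the radial Ornstein--Uhlenbeck operator of the plane, with eigenvalues $0,1,2,\ldots$ The potential $\V$ is small outside a shrinking disc. Inside, it is very large, its real part is essentially non-negative, and we have no useful control of its time derivative.

Let $\Pi_k$ be the projection onto the first $k+1$ eigenfunctions, and let $\kappa=k+\frac12$. As in \cite{Dev}, we gain positivity by adding an operator of finite rank:
\begin{equation}\label{finiterank}
(\A-\kappa)+2(\kappa-\A)\Pi_k=|\A-\kappa|\geq\tfrac12.
\end{equation}
Because a small disc in the plane has small capacity, the action of $\V$ on the range of $\Pi_k$ can be made small relative to \eqref{finiterank}. This is uniform for $k$ up to a small negative power of the radius of the disc. No theorem of \cite{Dev} applies in this setting, and we prove the estimate directly (Proposition \ref{mono}).

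For fixed $k$, the estimate shows that either one eigenfunction dominates, or $q$ decays faster than every exponential. For $k\simeq e^\tau$, it shows that in the latter case the body map is constant. In the former case, two moments of $u$ determine $\ell$, including the power of the logarithm.

\subsection{Plan of the paper}

Theorem \ref{one} is proved in Section \ref{sec2}, and Theorem \ref{rates} in Section \ref{sec3}. Corollary \ref{global} and Theorem \ref{main_intro} are deduced in Section \ref{sec4}.

\section{Proof of Theorem \ref{one}}\label{sec2}

We first describe the profile at a fixed time, assuming that $\q$ is bounded.

\begin{Lem}\label{static}
Assume that $|\q|\leq m$ on $[0,\rho]$, that $m\rho\leq\frac14$, and that $v_3(\rho)>0$. Then $v_3$ has exactly one zero $\lambda$ in $(0,\rho)$, and $\partial_rv_3(\lambda)\geq\frac3{4\lambda}$. With $\ell=\lambda\xi(\lambda)$,
\begin{equation}\label{close}
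|v-Q_\ell|\leq\begin{cases}2mr\log(\lambda/r),&0<r\leq\lambda,\\[2pt] \displaystyle\frac2r\int_0^r|\q|\,r'dr'\leq mr,&\lambda\leq r\leq\rho.\end{cases}
\end{equation}
Moreover, on $(0,\rho]$ and with absolute constants,
\begin{equation}\label{hq}
h\lesssim\min\Big(\sqrt{\frac r\lambda},\frac\lambda r\Big)+mr,\qquad |\q|\lesssim\|u_t\|_{L^2(B_\rho)}\sqrt{\log\Big(2+\frac r\lambda\Big)}.
\end{equation}
\end{Lem}

\begin{proof}
At a zero of $v_3$ we have $\partial_rv_3\geq\frac1r-m\geq\frac3{4r}$. Since $v_3(0)=-1$, the first assertion follows.

Consider the stereographic coordinates $w_\pm=\xi/(1\pm v_3)$. They satisfy $dw_\pm(X)=\mp w_\pm$, and $|dw_\pm(\q)|\leq|\q|$ where $\pm v_3\geq0$. Hence
$$|\partial_r(rw_+)|\leq r|\q|\ \text{ on }[\lambda,\rho],\qquad|\partial_r(w_-/r)|\leq m/r\ \text{ on }(0,\lambda].$$
For $Q_\ell$, the functions $rw_+$ and $w_-/r$ are constant, and $Q_\ell(\lambda)=v(\lambda)$. The inverse stereographic projections are $2$-Lipschitz, so integration from $\lambda$ gives \eqref{close}. The bound on $h$ follows, since $m\lambda\leq\frac14$.

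By \eqref{factor}, $\partial_r|\q|+\frac{1-v_3}r|\q|\leq|v_t|$ almost everywhere. Thus $\partial_r(r|\q|)\leq r|v_t|$ on $(0,\lambda)$, and $\partial_r|\q|\leq|v_t|$ on $(\lambda,\rho)$. Integrating and using the Cauchy--Schwarz inequality gives the bound on $\q$.
\end{proof}

The next identities will be used in both this section and the next. Define $F:S^2\to\C$ and $\hat q$ by
$$F(v)=\tfrac12(1+v_3)\xi,\qquad\hat q=dF_v(\q).$$

\begin{Lem}\label{ident}
One has
\begin{equation}\label{Fid}
\partial_r\big(rF(v)\big)=r\hat q+h^2\xi,\qquad\partial_tF(v)=\partial_r\hat q+\N,
\end{equation}
where $|\N|\lesssim\dfrac{h^2}{r}|\q|+h|\q|^2$.
\end{Lem}

\begin{proof}
We have $d\xi(X)=-v_3\xi$ and $dv_3(X)=h^2$. Hence $F+dF(X)=2(1-v_3)F=h^2\xi$, which is the first identity. By \eqref{factor}, the second holds with
$$\N=\frac{1-v_3}r\,dF(\q)-\nabla^2F(v_r,\q).$$
The estimate follows from $|dF|\lesssim1+v_3$, $|\nabla^2F|\lesssim h$ and $|v_r|\leq h/r+|\q|$.
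\end{proof}

\begin{Pro}\label{bounded}
For a singular solution, $\q$ is bounded on $B_1\times[1,T)$.
\end{Pro}

\begin{proof}
By Lemma \ref{epsreg} and \eqref{scaleinv}, it is enough to find $R>0$ such that $\int_{B_R}|\q(t)|^2\leq\varepsilon_0$ for all $t$ close to $T$. If there is no such $R$, we can find $t_j\to T$ and $R_j\to0$ with $\int_{B_{R_j}}|\q(t_j)|^2=\varepsilon_0/2$. Set
$$u_j(x,t)=u(R_jx,t_j+R_j^2t),\qquad-1\leq t\leq0.$$
Then $\iint|\partial_tu_j|^2\to0$ on bounded sets. By \eqref{scaleinv}, a subsequence converges, smoothly away from $x=0$, to a time-independent equivariant harmonic map $u_\infty$ of finite energy.

The energy identity on $B_1$ and \eqref{bogo} show that $\int_{B_1}|\q_j(t)|^2\to\varepsilon_0/2$ uniformly on $[-1,0]$. Indeed, the dissipation and the time derivatives at $r=1$ tend to zero. By Lemma \ref{epsreg}, $|\q_j|\leq m$ on $B_{1/2}\times[-\frac14,0]$ for some $m$. Hence $\int_{B_1}|\q_\infty|^2=\varepsilon_0/2>0$.

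A harmonic map of finite energy from $\R^2\setminus\{0\}$ to $S^2$ is holomorphic or antiholomorphic \cite{SU,EW}. Since $\q_\infty\not\equiv0$, the profile $v_\infty$ is a non-constant solution of $v_r=-X/r$. That is, $v_\infty(r)=Q_{\ell_0}(1/r)$ for some $\ell_0\neq0$. In particular,
$$v_\infty(0)=\n,\qquad\hat q_\infty(0)=4\ell_0\neq0.$$

Fix $\rho\leq\frac12$ such that $m\rho\leq\frac14$ and $v_\infty(\rho)$ lies in the open upper hemisphere. For large $j$, Lemma \ref{static} applies to $u_j(t)$ for every $t\in[-\frac14,0]$. For $0<\varepsilon\leq\rho$, Lemma \ref{ident} and \eqref{hq} then give
$$\int_0^\varepsilon|\N_j|\,dr\leq C\big(\|\partial_tu_j\|_{L^2(B_1)}+\varepsilon\big),$$
with $C$ independent of $j$, $t$ and $\varepsilon$. Integrate the second identity of \eqref{Fid} over $[0,\varepsilon]\times[-\frac14,0]$. Since $\hat q_j(0,t)=0$,
$$\Big[\int_0^\varepsilon F(v_j)\,dr\Big]_{t=-1/4}^{t=0}=\int_{-1/4}^0\hat q_j(\varepsilon,t)\,dt+\int_{-1/4}^0\int_0^\varepsilon\N_j\,dr\,dt.$$
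The left-hand side tends to $0$ by dominated convergence. Therefore $|\hat q_\infty(\varepsilon)|\leq C\varepsilon$. Letting $\varepsilon\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
In the coordinates of $\R^3$, \eqref{B} is a linear parabolic system for $\q$, whose coefficients obey scale-invariant bounds by \eqref{scaleinv}. Interior estimates and Proposition \ref{bounded} give $|D_r\q|\lesssim1/r$. Hence, by \eqref{factor},
\begin{equation}\label{vt}
|v_t|\lesssim1/r,\qquad r\leq\tfrac12,\ t\geq\tfrac32.
\end{equation}

Since $u$ is singular, Lemma \ref{epsreg} gives $\limsup_{t\to T}\int_{B_\rho}|\nabla u|^2\geq\varepsilon_0$ for every $\rho$. By \eqref{bogo} and Proposition \ref{bounded}, $v_3(\rho,T)$ stays away from $-1$ as $\rho\to0$. On the other hand, $u^*$ has finite energy, so the integrals $\int_0^1|\partial_rv_3|\,dr$ and $\int_0^1h^2dr/r$ are finite at time $T$. It follows that $v(\rho,T)\to\n$ as $\rho\to0$.

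We can therefore fix $r_1\leq\frac14$ and $t_1<T$ such that Lemma \ref{static} applies with $\rho=2r_1$ for all $t\in[t_1,T)$. It defines $\ell(t)$ and $\lambda(t)=|\ell(t)|$, and $\lambda(t)\to0$ as $t\to T$. By the implicit function theorem and \eqref{vt}, $|\lambda'|\lesssim1$. Hence $\lambda\lesssim T-t$.

Since $\partial_r(v-Q_\ell)=\q+(X(v)-X(Q_\ell))/r$, the bound on $\nabla(u-U_\ell)$ follows from \eqref{close}.

Finally, $\lambda(t')\simeq\lambda(t)$ for $t'\in[t-\lambda(t)^2,t]$. By \eqref{bogo} and \eqref{hq}, the energy of $u(t')$ in $B_{\varepsilon\lambda(t)}$ is $O(\varepsilon)$ at these times. Lemma \ref{epsreg} and parabolic regularity, with a small fixed $\varepsilon$, give $|\nabla^2u(t)|\lesssim\lambda^{-2}$ on $B_{\varepsilon\lambda/4}$. Thus $\nabla u(t)$ has bounded oscillation on $B_{\lambda^2}$. On $B_{r_1}\setminus B_{\lambda^2}$ we have
$$|\nabla u|=\frac{2\sqrt2\,\lambda}{r^2+\lambda^2}+O(|\log\lambda|).$$
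This proves the last assertion.
\end{proof}

\section{Proof of Theorem \ref{rates}}\label{sec3}

Throughout this section, $t$ is close to $T$ and
$$s=T-t,\qquad\tau=-\log s,\qquad y=r/\sqrt s,\qquad b=\lambda/\sqrt s.$$
By Theorem \ref{one}, $b\lesssim\sqrt s=e^{-\tau/2}$. A dot denotes $d/d\tau$.

\subsection{The equation in self-similar variables}

Let $e(r,t)\in T_vS^2$ be a unit vector field with $D_re=0$ everywhere and $D_te=0$ at $r=2r_1$. In the frame $(e,v\times e)$, the derivatives $D_r$ and $D_t$ become $\partial_r$ and $\partial_t+iS$. Here $S$ is real, $S(2r_1,t)=0$, and the curvature identity gives $|S_r|\leq|v_r||v_t|$. By \eqref{hq} and \eqref{vt}, for $\lambda\leq r\leq2r_1$,
\begin{equation}\label{outer}
h\lesssim\frac\lambda r+r,\qquad|v_r|\lesssim\frac\lambda{r^2}+1,\qquad|W|+|S|\lesssim\frac{\lambda^2}{r^4}+\frac\lambda{r^2}+|\log r|.
\end{equation}
Fix a smooth function $\eta(r)$, equal to $1$ on $[0,r_1]$ and to $0$ for $r\geq2r_1$, and put
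$$q=\eta\,\big(\q\cdot e+i\,\q\cdot(v\times e)\big).$$

We compare $q$ with $\hat q$. We have $|e_r|\leq|v_r|$ and $|e_t|\leq|v_t|+|S|$, so the $t$-derivative of $e(\sqrt s,t)$ is $O(s^{-1/2})$. Hence $e(\sqrt s,t)$ converges, at the rate $\sqrt s$, to a unit vector orthogonal to $\n$. After rotating the frame by a constant angle, this vector is $e^*=(1,0)\in\C\times\R$. By \eqref{outer}, on $(0,r_1]$,
$$|e-e^*|+|v-\n|\lesssim\min\big(1,\sqrt s\,(y+y^{-1})\big).$$
Since $dF_\n$ is the identity of $\C$, we conclude that
\begin{equation}\label{qhat}
|\hat q-q|+h^2|q|\lesssim s^{1/4}(y+y^{-1})^{1/2}|q|,\qquad r\leq r_1.
\end{equation}

We now regard $q$ as a function of $(y,\tau)$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$, where $d\nu=\frac12ye^{-y^2/4}dy$ on $(0,\infty)$. The operator $\A=-\partial_y^2-(\frac1y-\frac y2)\partial_y$ is associated with the form $\|f_y\|^2$. It has the orthonormal basis of eigenfunctions
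$$\phi_j(y)=\mathcal L_j(y^2/4),\qquad\A\phi_j=j\phi_j,\qquad\phi_j(0)=1,$$
where $\mathcal L_j$ are the Laguerre polynomials. One has $|\mathcal L_j(z)|\leq e^{z/2}$ for $z\geq0$, and $\mathcal L_j'=-\sum_{i<j}\mathcal L_i$ (see \cite{Sz}). Therefore
\begin{equation}\label{lag}
|\phi_j(y)|\leq2,\qquad|\phi_j'(y)|\leq jy,\qquad0\leq y\leq1.
\end{equation}
We write $q_j=\langle q,\phi_j\rangle$. By \eqref{B},
\begin{equation}\label{selfsim}
q_\tau+\A q+\V q=G,\qquad\V=s(W+iS)\mathbf 1_{r\leq2r_1}.
\end{equation}
The term $G$ comes from the cut-off. It is $O(s)$ and is supported in $r_1\leq r\leq2r_1$. Hence $\|G\|\lesssim s\omega$, where
$$\omega=\exp(-c_0e^\tau),\qquad c_0=r_1^2/8.$$
It is convenient to include $\omega$ in the norm. We set
$$Y^2=\|q\|^2+\omega^2,\qquad\PP=\int\frac{1-v_3}{y^2}|q|^2\,d\nu.$$
From \eqref{selfsim}, \eqref{Wlow} and Proposition \ref{bounded}, we get
\begin{equation}\label{energy}
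\frac12\frac d{d\tau}Y^2\leq-\sum_jj|q_j|^2-c_0e^\tau\omega^2-\PP+Ce^{-\tau}Y^2.
\end{equation}
In particular,
\begin{equation}\label{almost}
\sup_{\sigma\geq\tau}Y(\sigma)^2+\int_\tau^\infty\PP\,d\sigma\lesssim Y(\tau)^2.
\end{equation}

\subsection{The main estimate}

Given $M>0$, let $\beta=e^{-M\tau}$. Let $\chi(y,\tau)$ be the logarithmic cut-off equal to $0$ for $y\leq\beta^2$, to $2+\frac{\log y}{M\tau}$ on $[\beta^2,\beta]$, and to $1$ for $y\geq\beta$. Put $a_j=\langle\chi q,\phi_j\rangle$. By \eqref{lag},
\begin{equation}\label{aq}
|a_j-q_j|\leq\beta\|q\|.
\end{equation}
For an integer $k\geq0$, let $\kappa=k+\frac12$ and $K=k+2$, and define
\begin{gather*}
\Q_k=2\sum_{j\leq k}|a_j|^2-Y^2,\qquad\D_k=\sum_{j\geq0}|j-\kappa||q_j|^2+(c_0e^\tau-\kappa)\omega^2,\\
\delta=\sqrt{\frac{\log K}{M\tau}}+K^2\beta+(1+M)\tau e^{-\tau}.
\end{gather*}
The sum in $\D_k$ is the quadratic form of the operator \eqref{finiterank}. By Bessel's inequality, $|\Q_k|\leq Y^2$. If $K\leq c_0e^\tau$, then $\D_k\geq\frac12Y^2$.

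\begin{Pro}\label{mono}
There are $\delta_0,C>0$, independent of $k$ and $M$, with the following property. At every large time $\tau$ such that $b\leq\beta^5$, $K\leq c_0e^\tau$ and $\delta\leq\delta_0$, one has
\begin{equation}\label{modes}
\Big|\sum_{j\leq k}(\dot a_j+ja_j)\bar f_j\Big|\leq C\delta\,\D_k^{1/2}\Big(\sum_{j\leq k}(\kappa-j)|f_j|^2\Big)^{1/2}
\end{equation}
for all $f_0,\ldots,f_k\in\C$, and
\begin{equation}\label{cone}
\frac d{d\tau}\big(e^{2\kappa\tau}\Q_k\big)\geq e^{2\kappa\tau}\D_k.
\end{equation}
\end{Pro}

\begin{proof}
All constants in this proof are independent of $k$ and $M$. Let $f=\sum_{j\leq k}f_j\phi_j$, and denote the last factor of \eqref{modes} by $[f]$, so that $\|f\|^2\leq2[f]^2$. Testing \eqref{selfsim} against $\chi\phi_j$, we find
\begin{equation}\label{four}
\sum_{j\leq k}(\dot a_j+ja_j)\bar f_j=\langle\chi_yq,f_y\rangle+\langle\chi_\tau q,f\rangle+\langle\chi(G-\V q),f\rangle-\langle q_y,\chi_yf\rangle.
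\end{equation}
The derivatives of $\chi$ are supported in $[0,\beta]$, and
$$\|\chi_y\|^2\leq\frac1{2M\tau},\qquad|\chi_\tau|\leq\frac2\tau,\qquad\nu([0,\beta])\leq\frac{\beta^2}4.$$
By \eqref{lag} and the Cauchy--Schwarz inequality, on $[0,\beta]$ we have
$$|f|\leq2\Big(\sum_{j\leq k}\frac1{\kappa-j}\Big)^{1/2}[f]\lesssim\sqrt{\log K}\,[f],\qquad|f_y|\leq K^{3/2}\beta\|f\|.$$
The first two terms of \eqref{four} are therefore $O(K^2\beta\,Y[f])$.

On the support of $\chi$ we have $y\geq\beta^2\geq b$. There, \eqref{outer} gives
$$|\V|\lesssim\frac{b^2}{y^4}+\frac b{y^2}+(1+M)\tau e^{-\tau}\lesssim\delta.$$
So the third term is $O(\delta Y[f])$.

For the last term, split $q$ into the modes $j>2\kappa$ and the modes $j\leq2\kappa$. For the former we use $j\leq2(j-\kappa)$, and for the latter we use \eqref{lag}. This gives
$$\|\mathbf 1_{[0,\beta]}q_y\|\leq(2\D_k)^{1/2}+CK^{3/2}\beta^2Y\lesssim\D_k^{1/2}.$$
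Hence the last term is $O\big(\sqrt{\log K/(M\tau)}\,\D_k^{1/2}[f]\big)$. This proves \eqref{modes}.

By \eqref{aq}, the sums $\sum_{j\leq k}(\kappa-j)|a_j|^2$ and $\sum_{j\leq k}(\kappa-j)|q_j|^2$ differ by $O(K^2\beta Y^2)$. We now combine \eqref{energy} with \eqref{modes} for $f_j=a_j$:
\begin{align*}
\tfrac12\dot\Q_k+\kappa\Q_k&\geq2\sum_{j\leq k}(\kappa-j)|q_j|^2+\sum_{j\geq0}(j-\kappa)|q_j|^2+(c_0e^\tau-\kappa)\omega^2-C\delta\D_k\\
&=(1-C\delta)\D_k.
\end{align*}
Taking $\delta_0$ small gives \eqref{cone}.
\end{proof}

\subsection{Moments of the solution}

Let $\zeta(y)$ be a polynomial in $y^2$ multiplied by $e^{-y^2/4}$, and put
$$g(y)=\int_y^\infty\zeta(y')\frac{dy'}{y'},\qquad\M_\zeta(\tau)=\int_0^{r_1}F(v)\,\zeta(y)\,dr.$$
For a function $f$ on $(0,\infty)$, we also write
$$\Theta_f(b)=\int_0^\infty\frac{8z^3}{(1+z^2)^3}f(bz)\,dz.$$
The weight in this integral has total mass $2$. If $f$ is Lipschitz, then $\Theta_f(b)=2f(0)+O(b)$.

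\begin{Lem}\label{moments}
Let $\mathcal E=\lambda\sqrt s+s^{5/4}Y$. Then
\begin{align}
\M_\zeta&=s\int_0^\infty qg\,y\,dy+\ell\,\Theta_g(b)+O(\mathcal E),\label{M1}\\
\dot\M_\zeta&=-s\int_0^\infty q\Big(\zeta'+\frac y2\zeta\Big)dy-\ell\,\zeta(0)+O\big(\mathcal E+|\zeta(0)|\,s\PP^{1/2}\big).\label{M2}
\end{align}
\end{Lem}

\begin{proof}
The functions $g$, $\zeta$ and $\zeta'/y+\zeta/2$ all satisfy
\begin{equation}\label{test}
|f(y)|\lesssim(1+|\log y|)e^{-y^2/5}.
\end{equation}
Since $e^{-r_1^2/(5s)}$ is smaller than any power of $s$ times $\omega$, the boundary terms at $r=r_1$ and the tails of integrals beyond $r_1$ are $O(\mathcal E)$. There are no boundary terms at $r=0$. Integrating by parts in \eqref{Fid}, we obtain
\begin{align*}
\M_\zeta&=s\int\hat qg\,y\,dy+\int h^2\xi\,g\,dr+O(\mathcal E),\\
\dot\M_\zeta&=-s\int\hat q\Big(\zeta'+\frac y2\zeta\Big)dy-\frac12\int h^2\xi\,\zeta\,dr+s\int\N\zeta\,dr+O(\mathcal E),
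\end{align*}
where all integrals are over $r\leq r_1$. For the second line we used that $\partial_\tau\zeta(y)=\frac r2\partial_r\zeta(y)$ at fixed $r$.

By \eqref{qhat}, \eqref{test} and the Cauchy--Schwarz inequality, replacing $\hat q$ by $q$ costs $O(s^{5/4}Y)$.

Next, let $\xi_\ell$ be the first component of $Q_\ell$. By \eqref{close} and the boundedness of $\q$,
$$\big|h^2\xi-|\xi_\ell|^2\xi_\ell\big|\lesssim\frac{\lambda^2}{\lambda+r}+r\int_0^r|q|\,r'dr'.$$
Integrating this against a function $f$ that satisfies \eqref{test} gives
$$\int h^2\xi f\,dr=\ell\,\Theta_f(b)+O\big(\lambda^2\log^2b+s^2Y\big)=\ell\,\Theta_f(b)+O(\mathcal E),$$
because $\lambda\log^2b=\sqrt s\,b\log^2b\lesssim\sqrt s$. Also, $\ell\,\Theta_\zeta(b)=2\ell\zeta(0)+O(\mathcal E)$.

It remains to estimate the term with $\N$. The energy bound gives $\int h^2dy/y\lesssim1$. By the Cauchy--Schwarz inequality and $h^2\leq2(1-v_3)$,
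$$\int h|\q|^2|\zeta|\,dr\lesssim\sqrt s\,Y,\qquad\int\frac{h^2}r|\q|\,e^{-y^2/4}dr\lesssim\PP^{1/2}.$$
Finally, $\zeta-\zeta(0)e^{-y^2/4}=O(y^2e^{-y^2/5})$, and \eqref{qhat} gives $\int h^2|q|\,y\,e^{-y^2/5}dy\lesssim s^{1/4}Y$. The estimate of $\N$ in Lemma \ref{ident} now yields \eqref{M2}.
\end{proof}

We first apply the lemma to $\zeta=e^{-y^2/4}$, and we denote the corresponding moment by $\M_*$. In this case $\zeta'+\frac y2\zeta=0$ and $g(y)=-\log y+O(1+\log_+y)$. The linear form $\Xi(q)=\int_0^\infty qg\,y\,dy$ is bounded on $L^2(\nu)$. Since $\int_0^z\mathcal L_k=\frac z{k+1}\sum_{j\leq k}\mathcal L_j(z)$, we have
\begin{equation}\label{Xi}
\Xi(\phi_k)=\int_0^\infty\frac{e^{-z}}z\Big(\int_0^z\mathcal L_k\Big)dz=\frac1{k+1}.
\end{equation}
Formula \eqref{M1} reads
\begin{equation}\label{star1}
\M_*=2\ell\log(1/b)+s\,\Xi(q)+O(\lambda+s^{5/4}Y).
\end{equation}
By its definition, $\M_*=O(\sqrt s)$ tends to zero. So \eqref{M2} and \eqref{almost} give
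\begin{equation}\label{star2}
|\M_*(\tau)|\lesssim\int_\tau^\infty\big(\lambda+e^{-\sigma}\PP^{1/2}\big)d\sigma+s^{5/4}Y(\tau).
\end{equation}

\begin{Lem}\label{lamY}
For large $\tau$, one has $\lambda\lesssim sY/\tau$.
\end{Lem}

\begin{proof}
Let $\bar b(\tau)=\sup_{\sigma\geq\tau}b(\sigma)<\infty$, so that $\int_\tau^\infty\lambda\,d\sigma\leq2\sqrt s\,\bar b$. Since $\log(1/b)\geq\tau/3$, the estimates \eqref{star1}, \eqref{star2} and \eqref{almost} give
$$b\leq\frac C\tau\big(\bar b+\sqrt s\,Y\big).$$
Taking the supremum over later times and using \eqref{almost} again, we may replace $b$ by $\bar b$ on the left. For large $\tau$, the term $C\bar b/\tau$ can then be absorbed.
\end{proof}

\subsection{End of the proof}

Take $M=\frac1{20}$. For each fixed $k$, the assumptions of Proposition \ref{mono} hold for large $\tau$, and $\delta\lesssim\tau^{-1/2}$, with a constant that now depends on $k$. By \eqref{cone}, either $\Q_k>0$ for all large $\tau$, or $\Q_k\leq0$ for all large $\tau$. In the second case, integrating \eqref{cone} gives
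\begin{equation}\label{forward}
\int_\tau^\infty e^{2\kappa\sigma}\D_k\,d\sigma\leq e^{2\kappa\tau}Y(\tau)^2,
\end{equation}
and hence $Y\lesssim e^{-\kappa\tau}$ by \eqref{almost}. The rest of the proof consists of three claims.

\medskip
\noindent\emph{CLAIM 1: if $\Q_k$ is eventually non-positive for every $k$, then alternative \emph{(ii)} holds.}

\medskip
\noindent\emph{Proof of Claim 1.} In this case $Y$ decays faster than every exponential of $\tau$. By Lemma \ref{lamY}, so does $b$. We may therefore use Proposition \ref{mono} with any value of $M$. Fix $M\geq3$ such that $\sqrt{2/M}\leq\delta_0/2$. For large $\tau_0$, take $k=\lfloor c_0e^{\tau_0}/2\rfloor$. Then $\log K\leq2\tau_0$, and the assumptions of the proposition hold on all of $[\tau_0,\infty)$.

Since $e^{2\kappa\tau}\Q_k\to0$ as $\tau\to\infty$, \eqref{forward} holds at $\tau=\tau_0$ for this $k$. Using \eqref{almost} and the boundedness of $Y$, we obtain
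$$Y(\tau_0+2)^2\lesssim\int_{\tau_0+1}^{\tau_0+2}Y^2\,d\sigma\lesssim e^{-2\kappa}\lesssim\exp(-c_0e^{\tau_0}),$$
with constants independent of $\tau_0$. Thus $Y^2\lesssim e^{-c_1/s}$, where $c_1=c_0e^{-2}$. Lemma \ref{lamY} gives the bound on $\lambda$ stated in (ii).

For $\rho^2<4c_1$, we get
$$\int_{B_\rho}|\q(t)|^2\,dx\lesssim e^{\rho^2/(4s)}Y^2\to0.$$
Letting $t\to T$ in \eqref{close}, we find $u^*=\n$ on $B_\rho\setminus\{0\}$. By analyticity, $u^*\equiv\n$. \hfill$\Box$

\medskip
From now on we assume that some $\Q_k$ is eventually positive. We let $k$ be the smallest such integer, and we put $a=a_k$.

\medskip
\noindent\emph{CLAIM 2: for large $\tau$, one has $Y\simeq|a|$, and}
\begin{equation}\label{dom}
\|q-a\phi_k\|^2+\int_\tau^{\tau+1}\PP\,d\sigma\lesssim\tau^{-1/2}|a|^2,\qquad\log|a|=-k\tau+O(\sqrt\tau).
\end{equation}

\medskip
\noindent\emph{Proof of Claim 2.} Fix $\tau_2$ large, with $\Q_k(\tau_2)>0$. By \eqref{cone}, for $\tau\geq\tau_2$,
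\begin{equation}\label{backward}
Y(\tau)^2\gtrsim e^{-(2k+1)\tau},\qquad\int_{\tau_2}^\tau e^{(2k+1)\sigma}\D_k\,d\sigma\leq e^{(2k+1)\tau}Y(\tau)^2.
\end{equation}
By \eqref{modes},
\begin{equation}\label{aj}
|\dot a_j+ja_j|\lesssim\tau^{-1/2}\D_k^{1/2},\qquad j\leq k.
\end{equation}

Consider first the modes $j<k$, if there are any. By the minimality of $k$, \eqref{forward} holds for $k-1$, and $e^{j\tau}a_j\to0$. Moreover $\D_{k-1}\simeq\D_k$. Integrating \eqref{aj} from infinity and using the Cauchy--Schwarz inequality, we get
$$|a_j(\tau)|\lesssim\tau^{-1/2}\int_\tau^\infty e^{j(\sigma-\tau)}\D_{k-1}^{1/2}\,d\sigma\lesssim\tau^{-1/2}Y(\tau).$$

Next, let $Z=Y^2-\sum_{j\leq k}|a_j|^2\geq0$. By \eqref{aq}, $Z=\sum_{j>k}|q_j|^2+\omega^2+O(\beta Y^2)$. So \eqref{energy} and \eqref{aj} imply
\begin{equation}\label{Z}
\tfrac12\dot Z+(k+1)Z+\PP\leq C\tau^{-1/2}\D_k.
\end{equation}
Since $e^{-(\tau-\sigma)}\sigma^{-1/2}\lesssim\tau^{-1/2}$ for $\tau_2\leq\sigma\leq\tau$, \eqref{Z} and \eqref{backward} give
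$$Z(\tau)\lesssim e^{-2(k+1)\tau}+\int_{\tau_2}^\tau e^{-2(k+1)(\tau-\sigma)}\sigma^{-1/2}\D_k\,d\sigma\lesssim\tau^{-1/2}Y(\tau)^2.$$
This proves that $Y\simeq|a|$, and it gives the bound on $q-a\phi_k$.

By \eqref{backward} and \eqref{almost}, $\int_\tau^{\tau+1}\D_k\,d\sigma\lesssim|a(\tau)|^2$. Integrating \eqref{Z} over $[\tau,\tau+1]$ gives the bound on $\PP$. Integrating \eqref{aj} with $j=k$ gives
$$a(\tau+1)=e^{-k}a(\tau)\big(1+O(\tau^{-1/2})\big).$$
Iteration yields the estimate of $\log|a|$. \hfill$\Box$

\medskip
\noindent\emph{CLAIM 3: one has}
\begin{equation}\label{ella}
\ell=-\frac{sa}{(k+1)(2k+1)\,\tau}\big(1+O(\tau^{-1/4})\big).
\end{equation}

\medskip
\noindent\emph{Proof of Claim 3.} By Lemma \ref{lamY}, \eqref{dom} and \eqref{almost}, the right-hand side of \eqref{star2} is $O(\tau^{-1/4}s|a|)$. Inserting this in \eqref{star1}, and using \eqref{Xi} and \eqref{dom}, we obtain
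$$2\ell\log(1/b)=-\frac{sa}{k+1}\big(1+O(\tau^{-1/4})\big).$$
In particular, $b\log(1/b)\simeq\sqrt s\,|a|$. By \eqref{dom}, it follows that
$$\log(1/b)=\big(k+\tfrac12\big)\tau+O(\sqrt\tau).$$
These two formulas give \eqref{ella}. \hfill$\Box$

\medskip
We can now conclude. Apply Lemma \ref{moments} with $g=\phi_ke^{-y^2/4}$, that is, with $\zeta=-yg'$, and denote the moment by $\M$. Then $g(0)=1$ and $\zeta(0)=0$. Laguerre's equation gives $\zeta'+\frac y2\zeta=(k+1)yg$. Since $\mathcal E\lesssim s^{5/4}|a|$, we find
$$\M=2sq_k+2\ell+O(s^{5/4}|a|),\qquad\dot\M=-2(k+1)sq_k+O(s^{5/4}|a|).$$
By \eqref{aq} and \eqref{ella}, $\M=2sa(1+O(1/\tau))$. Eliminating $q_k$ and using \eqref{ella} again,
$$\frac{\dot\M}{\M}=-(k+1)+\frac{2(k+1)\ell}{\M}+O(s^{1/4})=-(k+1)-\frac1{(2k+1)\tau}+O(\tau^{-5/4}).$$
The error is integrable. Hence there is $c'\in\C\setminus\{0\}$ such that
$$\M=c'\,e^{-(k+1)\tau}\,\tau^{-\frac1{2k+1}}\big(1+O(\tau^{-1/4})\big).$$
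By \eqref{ella},
$$\ell=-\frac{c'}{2(k+1)(2k+1)}\,e^{-(k+1)\tau}\,\tau^{-\frac{2k+2}{2k+1}}\big(1+O(\tau^{-1/4})\big).$$
This is (i) with $L=k+1$. The rates in (i) and (ii) are incompatible, so Theorem \ref{rates} is proved. \hfill$\Box$

\section{Proof of Corollary \ref{global} and Theorem \ref{main_intro}}\label{sec4}

\begin{proof}[Proof of Corollary \ref{global}]
It is enough to show that $u^*\not\equiv\n$.

Suppose first that $D=B_R$, with boundary profile $v(R)\neq\n$. The energy bound gives $|v(r,t)-v(R)|\lesssim\sqrt{\log(R/r)}$, uniformly in $t$. Hence $v(r,T)\to v(R)$ as $r\to R$, and $u^*\not\equiv\n$.

Suppose now that $D=\R^2$ and $u^*\equiv\n$. Let $\rho>0$. By equivariance and Lemma \ref{epsreg}, $\nabla u$ is bounded on $\{|x|>\rho\}\times[T/2,T]$. The function $f(x,t)=u(x,T-t)-\n$ thus satisfies
$$|f_t+\Delta f|=|\nabla f|^2\leq C|\nabla f|,\qquad f(\cdot,0)=0,$$
on $\{|x|>\rho\}\times[0,T/2]$. By Theorem \ref{BU}, it vanishes there. As $\rho$ is arbitrary, $u(t)\equiv\n$ for $t\in[T/2,T)$. This contradicts $u(0,t)=-\n$.
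\end{proof}

\begin{proof}[Proof of Theorem \ref{main_intro}]
As above, $\nabla u$ is bounded on $\{|x|>\rho\}\times[T/2,T)$ for every $\rho>0$. So $u$ is a singular solution, and Theorem \ref{one} gives $\|\nabla u(t)\|_\infty\sim2\sqrt2/\lambda(t)$. By Corollary \ref{global}, $\lambda$ obeys \eqref{RL} for some $L\geq1$. The normalizations made in Section 1.2 affect only the constant.
\end{proof}

\end{document}
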